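\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\def\proof{{\noindent\bf Proof:\hspace{4pt}}}
\def\endproof{\hfill$\square$\vspace{6pt}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\title{{\bf\Large Soliton Resolution for the Regularized Benjamin-Ono Equation in the Energy Space}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove soliton resolution for the regularized Benjamin-Ono equation on the line, for every initial datum in the energy space $H^{1/2}$. As $t\to\infty$, the solution splits into solitary waves which move away from each other and a remainder which vanishes in $L^p$, $2<p<\infty$, and in the energy norm outside the cone of linear group velocities. No smallness, symmetry or spatial decay is assumed, and the convergence holds along all times. The equation is not believed to be integrable. The proof rests on an exact virial identity whose right-hand side is a sum of squares. As applications, all solitary waves are asymptotically stable and there are no breathers.
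\end{abstract}

\section{Introduction}
This paper describes the long time behavior of all finite energy solutions of the regularized Benjamin-Ono (rBO) equation
\begin{equation}\label{rbo}
u_t+u_x+uu_x+\Hi u_{xt}=0,\qquad x\in\R .
\end{equation}
Here $u$ is real and $\Hi$ is the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$. The equation models long internal waves in a deep two-layer fluid. It is related to the Benjamin-Ono (BO) equation \cite{Ben,Ono} as the BBM equation is related to the KdV equation. The BO equation is completely integrable, whereas the computations of Kalisch and Bona \cite{KB} indicate that (\ref{rbo}) is not.

We shall use two conservation laws,
\[
F(u)=\frac12\int (u^2+u\Hi u_x)\,dx,\qquad P(u)=\int\Big(\frac12u^2+\frac16u^3\Big)dx .
\]
The first singles out the energy space $H^{1/2}(\R)$. Global well-posedness was proved for smooth data in \cite{KB}, and in the energy space by He and Mammeri \cite{HM}. The group velocities $(1+|\xi|)^{-2}$ of linear waves lie in $[0,1]$. For every other speed there is a solitary wave $Q_c(x-ct)$,
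\begin{equation}\label{Q}
Q_c(x)=\frac{4(c-1)}{1+\left(\frac{c-1}{c}x\right)^2},\qquad c\in I:=(-\infty,0)\cup(1,\infty).
\end{equation}

The orbital stability of these waves for $c>1$ is due to Albert, Bona and Henry \cite{ABH}. Angulo, Scialom and Banquet \cite{ASB}, whose paper is our starting point, proved it for their periodic counterparts. Behind this stability theory stands the expectation that travelling waves govern the evolution of \emph{arbitrary} data: on the line, every solution should resolve into solitary waves and radiation. For the fractional BBM family, which contains (\ref{rbo}), this is supported by the simulations of Klein and Saut \cite{KS}.

Results of this type are known for integrable equations, beginning with KdV \cite{ES}. For the BO equation, soliton resolution was recently proved by Gassot, G\'erard and Miller \cite{GGM} by means of an explicit formula for the solution; see \cite{BKV,GG,PT} for larger classes of data. Without integrability, it is known for energy critical wave equations with symmetry, see for instance \cite{DKM,JL}. For non-integrable equations of KdV or BBM type, the available theory describes solutions near solitary waves or their sums \cite{MM,MW,ElD,CDM}, or gives decay in particular regions \cite{KwM}. We have found no result in the literature even on the asymptotic stability of (\ref{Q}).

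Our main result, Theorem \ref{main}, states that every solution of (\ref{rbo}) in $H^{1/2}(\R)$ has the form
\[
u(t)=\sum_jQ_{c_j}(\cdot-x_j(t))+w(t),\qquad \frac{x_j(t)}t\to c_j,\quad |x_j(t)-x_k(t)|\to\infty\ \ (j\ne k).
\]
The remainder tends to zero in $L^p(\R)$ for $2<p<\infty$, and in the energy norm outside $-\epsilon t<x<(1+\epsilon)t$ for every $\epsilon>0$. The sum may be empty, and the theorem allows infinitely many waves with $c_j\to1$. We do not assert that the speeds are distinct, or that $w$ approaches a linear solution.

The proof starts from the following fact. For each $c\in\R$ there are constants $\lambda,\beta$ such that, formally,
\begin{equation}\label{formal}
\frac d{dt}\left[\int(x-ct)\rho\,dx-\frac\beta{12}\int(\Hi u)^3dx\right]=\cD_c(u),
\end{equation}
where $\rho$ is the density of $P-\lambda F$ and $\cD_c(u)$ is a sum of three squares. It vanishes only at zero and at the solitary waves of speed $c$. We localize (\ref{formal}) with the Poisson kernel of a point that moves in the upper half-plane. Choosing the path of this point, we show that $\cD_c$ is integrable in time along every asymptotic profile of $u$ which travels with speed $c$. The only remaining obstruction is a cluster of several waves with the same speed, and it is excluded by their mutual repulsion.

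Several ideas come from earlier work. Tao \cite{Tao} compared the centers of two conserved densities for the defocusing generalized KdV equation. The use of asymptotic profiles and of a rigidity theorem follows Martel and Merle \cite{MM}. Poisson weights were used for the BO equation by Kenig and Martel \cite{KM}, see also \cite{MP}. The integration along paths imitates the Harnack inequality of Li and Yau \cite{LY}.

The plan is as follows. Section 2 contains the notation and some known results, and Section 3 treats the Cauchy problem. In Section 4 we prove the monotonicity formula and in Section 5 the rigidity theorem. Section 6 identifies the asymptotic profiles. The main theorem and its applications are proved in Section 7.

\section{Notation and preliminaries}
We write $\|\cdot\|$ for the norm of $L^2(\R)$ and $(g,h)=\int gh\,dx$. We put
\[
D=\Hi\partial_x,\qquad M=1+D,\qquad q=M^{-1}\big(u+\tfrac12u^2\big).
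\]
Then (\ref{rbo}) reads $u_t=-q_x$, and $F(u)=\frac12\|M^{1/2}u\|^2$. The constants in $\lesssim$ and $O(\cdot)$ may depend on the speed $c$ under consideration and on an upper bound for $F(u)$.

Let $\varphi$ be smooth and bounded together with its derivatives. Let $T$ be a Fourier multiplier with Lipschitz symbol, such as $M^{\pm1/2}$ or $M^{-1}$, and let $K_\varphi=\partial_x[\Hi,\varphi]\partial_x$. Young's inequality in Fourier variables gives
\begin{equation}\label{comm}
\|[T,\varphi]\|_{L^2\to L^2}\lesssim\|\widehat{\varphi'}\|_{L^1},\qquad \|K_\varphi\|_{L^2\to L^2}\lesssim\|\widehat{\varphi''}\|_{L^1}.
\end{equation}
For the second bound, note that $|\xi\xi'|\le|\xi-\xi'|^2$ when $\xi\xi'<0$.

With $\kappa=c-1$ one has $\|Q_c\|^2=8\pi\kappa c$, $\|D^{1/2}Q_c\|^2=4\pi\kappa^2$ and $\int Q_c^3=24\pi\kappa^2c$. Hence
\begin{equation}\label{values}
F(Q_c)=2\pi(c-1)(3c-1),\qquad P(Q_c)=4\pi(c-1)c^2 .
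\end{equation}
After rescaling, the next statements are known facts about the BO soliton. Part (a) is due to Amick and Toland \cite{AT}; a solution has a constant sign because $(D+1)^{-1}$ has a positive kernel. For (b) see \cite{BBS,FL}, and for (c) see \cite{FL}.

\begin{theo}\label{known}
Let $c\in I$.

(a) The nonzero solutions in $H^{1/2}$ of $cDU+(c-1)U=\frac12U^2$ are the translates of $Q_c$.

(b) The kernel of $cD+c-1-Q_c$ in $L^2$ is spanned by $Q_c'$.

(c) $|\int u^3|\le\frac3{2\sqrt\pi}\|D^{1/2}u\|\,\|u\|^2$, with equality only for the functions $A/(1+B^2(x-x_0)^2)$.
\end{theo}

\begin{lemm}\label{var}
If $c\in I$, $F(u)=F(Q_c)$ and $P(u)=P(Q_c)$, then $u$ is a translate of $Q_c$.
\end{lemm}
\proof
Write $\|D^{1/2}u\|^2=4\pi s^2$, where $s$ has the sign of $c$. By (\ref{values}),
\[
(1+s)\|u\|^2=(1+s)(2F(u)-4\pi s^2)=2P(u)-4\pi(s-\kappa)^2(s+2\kappa+1).
\]
By Theorem \ref{known}(c), the left-hand side is at least $2P(u)$ if $c>1$ and at most $2P(u)$ if $c<0$. Since $s+2\kappa+1$ has the sign of $c$, we get $s=\kappa$ and equality in (c). Thus $u$ is an extremal with the same values of $\|u\|$, $\|D^{1/2}u\|$ and $\int u^3$ as $Q_c$.
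\endproof

\begin{remark}\label{centers}\rm
Let $x_n^1<\dots<x_n^N$ have gaps tending to infinity, let $y_n^1\le\dots\le y_n^N$, and set $g_n=\sum_j[Q_c(\cdot-x_n^j)-Q_c(\cdot-y_n^j)]$. If $g_n(\cdot+x_n^j)\to0$ in distributions for each $j$, then $y_n^j-x_n^j\to0$. Indeed, integration shows that a finite sum of translates of $Q_c$ equals $Q_c$ only if it has a single term.
\end{remark}

We also need the standard profile decomposition with respect to translations, see \cite{Ge,HK}.

\begin{theo}\label{prof}
A bounded sequence in $H^{1/2}$ has a subsequence $u_n$ with the following property. There are $N\in\{0,1,\dots,\infty\}$ and $N$ sequences $x_n^j$, with $|x_n^j-x_n^k|\to\infty$ for $j\neq k$, such that $u_n(\cdot+x_n^j)\rightharpoonup U^j\ne0$ and $\sum_jF(U^j)\le\liminf F(u_n)$. Moreover $w_n^J=u_n-\sum_{j\le J}U^j(\cdot-x_n^j)$ satisfies
\[
\lim_{J\to N}\limsup_{n\to\infty}\|w_n^J\|_{L^p}=0,\qquad 2<p<\infty .
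\]
\end{theo}
Here and below, $J\to N$ means $J=N$ when $N$ is finite.

\section{Well-posedness and local conservation laws}
We recall the proof of the result of \cite{HM}, which follows Yudovich's method, because we need the weak continuity of the flow.

\begin{prop}\label{wp}
For each $u_0\in H^{1/2}$, equation (\ref{rbo}) has a unique solution $u\in L^\infty(\R;H^{1/2})$ with $u(0)=u_0$. It belongs to $C(\R;H^{1/2})$ and conserves $F$ and $P$. For each $t$, the map $u_0\mapsto u(t)$ preserves weak convergence and strong convergence of sequences in $H^{1/2}$.
\end{prop}
\proof
The operator $\partial_xM^{-1}$ is bounded on $L^2$, so solutions are Lipschitz in time with values in $L^2$. Let $w$ be the difference of two solutions with the same datum. H\"older's inequality and the bound $\|g\|_{L^p}\lesssim\sqrt p\,\|g\|_{H^{1/2}}$ give $\|w_t\|\lesssim\epsilon^{-1/2}\|w\|^{1-\epsilon}$ for small $\epsilon>0$. Hence $\|w(t)\|\le(C\sqrt\epsilon\,|t|)^{1/\epsilon}$, and $w=0$.

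By the Arzel\`a--Ascoli theorem, a bounded sequence of solutions has a subsequence which converges to a solution, weakly in $H^{1/2}$ at each time. Together with uniqueness this gives weak continuity. Applied to the smooth global solutions of \cite{KB}, it gives existence with $F(u(t))\le F(u_0)$. Solving backwards from time $t$ we get equality. The conservation of $F$ turns weak convergence into strong convergence, and the remaining assertions follow.
\endproof

Define $P_\varphi=\int\varphi(\frac12u^2+\frac16u^3)$ and $F_\varphi=\frac12(\varphi u,Mu)$. By (\ref{comm}),
\begin{equation}\label{Fpos}
F_\varphi=\frac12\int\varphi\,|M^{1/2}u|^2+O(\|\widehat{\varphi'}\|_{L^1}).
\end{equation}

\begin{lemm}\label{local}
If $\widehat{\varphi'},\widehat{\varphi''}\in L^1$, then every solution satisfies
\[
\frac{dP_\varphi}{dt}=\frac12\int\varphi'q^2-\frac12(q,K_\varphi q),\qquad
\frac{dF_\varphi}{dt}=\int\varphi'\Big(\frac{uq}2+\frac{u^3}{12}\Big)-\frac12(u,K_\varphi q).
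\]
\end{lemm}
\proof
By Proposition \ref{wp} we may assume that $u$ is smooth. The first derivative equals $-\int\varphi(q+Dq)q_x$, and $(q,K_\varphi q)=2\int\varphi q_xDq$. The second equals $(\varphi u,Mu_t)+\frac12(u,[D,\varphi]u_t)$. Here $(\varphi u,Mu_t)=\int\varphi'(\frac12u^2+\frac13u^3)$ and $[D,\varphi]u_t=-\varphi'Dq-K_\varphi q$. It remains to insert $Dq=u+\frac12u^2-q$.
\endproof

\section{A monotonicity formula}
Fix $c\in\R$ and define
\[
\begin{array}{ll}
\alpha=\beta=\gamma=\lambda=\sqrt c&\text{if }0\le c\le1,\\[4pt]
\alpha=\dfrac{1+c}2,\quad\beta=\dfrac{2c}{3c-1},\quad\gamma=c,\quad\lambda=\dfrac{2c^2}{3c-1}&\text{if }c\in I .
\end{array}
\]
Then $0<\beta<1$ unless $c\in\{0,1\}$. The function $\lambda(c)$ is continuous and increasing, and on $I$ we have $\lambda'(c)>0$ and $P(Q_c)=\lambda(c)F(Q_c)$. Given a real constant $b$, set
\begin{gather*}
v=\Hi u-b,\qquad f=u+iv,\qquad \rho=\tfrac12u^2+\tfrac16u^3-\tfrac\lambda2uMu,\\
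r=q-\gamma u,\qquad z=q-\alpha u-\tfrac18|f|^2 .
\end{gather*}
The quantity in (\ref{formal}) is
\[
\cD_c(u)=\beta\|z\|^2+\tfrac{1-\beta}2\|r\|^2+\tfrac\beta2\|D^{1/2}r\|^2,\qquad\text{with }b=0 .
\]

\begin{lemm}\label{alg}
For smooth $u$ we have the pointwise identities
\begin{align}
&\tfrac12q^2-\lambda\big(\tfrac12uq+\tfrac1{12}u^3\big)-c\rho+\tfrac\beta4v^2Dq
=\beta z^2+\tfrac{1-\beta}2r^2+\tfrac\beta2rDr\notag\\
&\hspace{2.5cm}-\tfrac{\beta\gamma}2(uDr-rDu)+\tfrac{\beta(\alpha-1)}{12}\re f^3-\tfrac\beta{64}\re f^4,\label{id1}\\
&v^3=6v(r-z)+3(\gamma-\alpha)\im f^2-\tfrac14\im f^3 .\label{id2}
\end{align}
If $c\neq0$ and $k=1-\frac{3\lambda}{2\gamma}$, then also
\begin{equation}\label{id3}
\rho=\tfrac\lambda{2\gamma}uDr+\big(1-\tfrac\lambda\gamma\big)ur-kuz+\tfrac k{24}\re f^3 .
\end{equation}
\end{lemm}
\proof
In (\ref{id1}) use $rDr-\gamma(uDr-rDu)=(q-2\gamma u)Dq+\gamma^2uDu$ and $Dq=u+\frac12u^2-q$. The coefficients of $u^2v^2$, $qv^2$, $qu^2$, $uv^2$ and $q^2$ agree identically. Those of $uDu$, $uq$, $u^3$ and $u^2$ agree because
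\begin{gather*}
c\lambda=\beta\gamma^2,\qquad\lambda=4\beta(\alpha-\gamma)+2\gamma-\beta,\qquad\lambda+2c=\beta(1+6\gamma-4\alpha),\\
c(\lambda-1)=2\beta\alpha^2+(1-\beta)\gamma^2-2\beta\gamma
\end{gather*}
in both ranges of $c$. The other identities follow from
\begin{equation}\label{rz}
r-z=(\alpha-\gamma)u+\tfrac18|f|^2,
\end{equation}
together with $Mr=u+\frac12u^2-\gamma Mu$ and $\frac\lambda{2\gamma}+k(\alpha-\gamma)=\frac12$.
\endproof

We now introduce the weights. For $\zeta=y+iL$ with $L\ge2$, define the real functions $\omega,\tilde\omega,\varphi,X$ and the complex function $\psi$ by
\[
\tilde\omega+i\omega=\frac1{\pi(x-\zeta)},\qquad\varphi(x)=\int_{-\infty}^x\omega,\qquad X=\frac{|x-\zeta|}L,\qquad\psi=\frac{\sqrt{L/\pi}}{x-\zeta}.
\]
Thus $\omega=|\psi|^2=(\pi LX^2)^{-1}$ is the Poisson kernel, $\tilde\omega=\Hi\omega$, and $|\omega'|,|\tilde\omega'|\le\omega/L$. We write $\av g=\int\omega g$, and for the rest of this section we choose
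\[
b=\av{\Hi u},\qquad a=\av u .
\]
The function $f+ib$ belongs to the Hardy spaces of the upper half-plane with exponents $2\le p<\infty$, and $f(\zeta)=a$. Therefore
\begin{equation}\label{poisson}
\av{f^n}=a^n,\qquad\int\omega'f^n=-na^{n-1}f'(\zeta),\qquad\int\psi\re f^3=i\sqrt{\pi L}\,(a^3-ib^3).
\end{equation}
The last formula is the Schwarz integral formula for $f^3-ib^3\in L^2$. Finally, put
\[
g^\sharp(s)=\frac1\pi\int\frac{g(x)\,dx}{(x-y-is)^2},\qquad\cN(g)^2=\int_L^\infty|g^\sharp(s)|^2ds,
\]
and $a_1=L|f'(\zeta)|=L|u^\sharp(L)|$. Note that $|a|,a_1\le\av{|u|}$.

\begin{lemm}\label{weights}
For real $g,h\in H^{1/2}$ the following hold.

(a) $[D,\psi]g=-(x-\zeta)^{-1}\Hi(\psi g)$ and $[D,\omega]u=\omega'v+a\tilde\omega'$.

(b) $(\omega g,Dg)=\|D^{1/2}(\psi g)\|^2-\frac1{2L}\av g^2$.

(c) $|(g,K_\varphi h)|\le\cN(g)\cN(h)$. Moreover, for $g\in L^2$,
\[
\cN(g)+L\,\cN(Dg)\lesssim L^{-1/2}\av{g^2}^{1/2},\qquad\cN(g)\lesssim L^{-3/2}\int|g|X^{-3/2}.
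\]

(d) $\av{q^2}\lesssim\av{u^2}$.
\end{lemm}
\proof
We have $Dg(x)=\frac1\pi\,\mathrm{p.v.}\int\frac{g(x)-g(x')}{(x-x')^2}dx'$ and $\psi(x)-\psi(x')=-\frac{x-x'}{x-\zeta}\psi(x')$. This gives the first formula in (a). By partial fractions,
\begin{equation}\label{rank}
\Big[\Hi,\frac1{x-\zeta}\Big]g=\frac1{\pi(x-\zeta)}\int\frac{g(x')}{x'-\zeta}\,dx'=\frac{i\av g-\av{\Hi g}}{x-\zeta}.
\end{equation}
Hence $[D,(x-\zeta)^{-1}]u=-(v+ia)(x-\zeta)^{-2}$, whose imaginary part gives the second formula. Part (b) follows from
\[
\|D^{1/2}(\psi g)\|^2-(\omega g,Dg)=\frac1{2\pi}\iint\frac{|\psi(x)-\psi(x')|^2}{(x-x')^2}g(x)g(x')\,dx\,dx',
\]
in which the quotient equals $\frac\pi L\omega(x)\omega(x')$.

Since $\partial_L\varphi=-\tilde\omega$ and $K_\varphi\to0$ as $L\to\infty$, formula (\ref{rank}) yields $(g,K_\varphi h)=-\re\int_L^\infty g^\sharp h^\sharp\,ds$. For $s\ge L$,
\[
|g^\sharp(s)|+L|(Dg)^\sharp(s)|\lesssim\int\frac{|g(x)|}{|x-\zeta|}\,\frac{dx}{|x-y|+s}.
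\]
Hilbert's integral inequality gives the first bound for $\cN$. The second is Minkowski's inequality.

For (d), write $M(\psi q)=\psi u+\frac12\psi u^2+[D,\psi]q$. As $M^{-1}$ maps $L^1$ into $L^2$, we get $\|\psi q\|\le(1+C\|u\|)\|\psi u\|+L^{-1}\|\psi q\|$.
\endproof

The next lemma is needed only for $c=0$.

\begin{lemm}\label{nojump}
If $g=u+\frac12u^2$, then $\av{u^2}\lesssim\av{g^2}$.
\end{lemm}
\proof
Let $A=\{u<-\frac32\}$ and $B=\{-\frac32\le u\le-\frac12\}$. Then $u^2\lesssim g^2+1_A$ and $1_B\lesssim g^2$, so it suffices to prove $\av{1_A}\lesssim\av{1_B}$. Almost every point of $A$ is the center of an interval $Y$ with $|A\cap Y|=\frac12|Y|$, and $|Y|\le2|A|\lesssim1$.

We claim that $|B\cap Y|\gtrsim|Y|$. If this failed along a sequence, we would rescale the intervals to $(0,1)$ and consider $\min(1,\max(0,-u-\frac12))$. The $H^{1/2}$ seminorm is scale invariant. By compactness we would obtain a set of measure $\frac12$ whose indicator belongs to $H^{1/2}(0,1)$, which is impossible \cite{Br}. Since $\omega$ varies by a bounded factor on intervals of bounded length, Vitali's covering lemma completes the proof.
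\endproof

The localized forms of the two sides of (\ref{formal}) are
\begin{align*}
\cM(u,\zeta)&=P_\varphi-\lambda F_\varphi-\tfrac\beta{12}\av{v^3},\\
\delta(u,\zeta)^2&=\beta\av{z^2}+\tfrac{1-\beta}2\av{r^2}+\tfrac\beta2\|D^{1/2}(\psi r)\|^2 .
\end{align*}
Since $|b|\lesssim L^{-1/2}$, we have $\av{|v|^3}\lesssim L^{-1}$ and $|\cM|\lesssim1$. We fix the exponents
\begin{equation}\label{exps}
(m,\sigma)=(2,2)\ \text{ if }c\in I,\qquad(\tfrac{12}7,\tfrac52)\ \text{ if }0<c\le1,\qquad(\tfrac87,9)\ \text{ if }c=0 .
\end{equation}
What will matter is that $\theta:=\sigma(1-\frac1m)$ equals $1$ for $c\in I$ and exceeds $1$ for $c\in[0,1]$.

\begin{theo}\label{mono}
Let $u$ be a solution. There are $L_0$ and $C$, depending only on $c$ and a bound for $F(u)$, with the following property. Let $\zeta(t)$ be a piecewise $C^1$ path such that $L\ge L_0$ and $\eta:=\dot\zeta-c$ satisfies $|\eta|\le1$. Then, in integrated form,
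\begin{equation}\label{ineq}
\frac d{dt}\cM(u(t),\zeta(t))\ge\frac12\delta^2-C\Big(\frac{|\eta|^m}L+\frac1{L^{1+\sigma}}\Big).
\end{equation}
\end{theo}
\proof
By Proposition \ref{wp} we may assume that $u$ is smooth. We have
\[
\varphi_t=-c\omega-(\pi L)^{-1/2}\im(\eta\psi),\qquad\omega_t=-c\omega'+O(|\eta|\omega/L),\qquad v_t=-Dq-\dot b .
\]
We differentiate $\cM$ using Lemma \ref{local}, and apply (\ref{id1}), (\ref{poisson}) and Lemma \ref{weights}(a),(b). The result is
\begin{equation}\label{exact}
\frac{d\cM}{dt}=\delta^2-\frac\beta{64}a^4+R_1+\dots+R_5,
\end{equation}
where
\begin{gather*}
R_1=\frac{\beta(\alpha-1)}{12}a^3-\frac\beta{4L}\av r^2,\qquad R_2=-\frac12(q-\lambda u,K_\varphi q),\\
R_3=\frac{\beta c}{12}\int\omega'v^3-\frac{\beta\gamma}2\int r(\omega'v+a\tilde\omega'),\qquad R_4=\frac\beta4\dot b\av{v^2},\\
R_5=-(\pi L)^{-1/2}\im\Big(\eta\int\psi\rho\Big)+O\big(\beta|\eta|L^{-1}\av{|v|^3}\big).
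\end{gather*}
Call a term \emph{admissible} if, for every $\epsilon>0$ and all sufficiently large $L$, its absolute value is at most $\epsilon\delta^2+C_\epsilon(|\eta|^mL^{-1}+L^{-1-\sigma})$. We shall show that every $R_j$ is admissible, and that $\beta a^4/64$ is at most $\frac29\delta^2$ plus an admissible term.

\medskip
\noindent\emph{General bounds for $c\neq0$.} Put $S=\av{X^{1/4}|f|^2}$ and $\mu=LS$. Then $\mu\lesssim1$, $\av{|f|^4}\lesssim L^{-1}$, and $a^2+a_1^2+\av{q^2}+\av{r^2}\lesssim S$.

Inserting (\ref{id2}) in $R_3$ produces the main term $\frac\beta2\int\omega'v\,((c-\gamma)r-cz)$. The quantity $\delta^2$ controls $\av{r^2}$ except when $c=1$, and then $c-\gamma=0$. With (\ref{poisson}) we obtain
\begin{equation}\label{R3}
|R_3|\lesssim L^{-1}\big(S^{1/2}\delta+|a|\av{|r|}+|\gamma-\alpha||a|a_1+a^2a_1\big).
\end{equation}
Next, $\dot b=\int\omega_tv-\av{Dq}=-\int\tilde\omega'(q-cu)+O(|\eta|L^{-1}S^{1/2})$, so
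\begin{equation}\label{R4}
|R_4|\lesssim L^{-1}S\big(\av{|q-cu|}+|\eta|S^{1/2}\big).
\end{equation}
For $R_5$ we use (\ref{id3}), in which the coefficient of $ur$ vanishes if $0<c\le1$. By Lemma \ref{weights}(a),
\[
\Big|\int\psi uDr\Big|\le|(u,D(\psi r))|+|(u,[D,\psi]r)|\lesssim\delta+L^{-1/2}S .
\]
Using also (\ref{poisson}) and $\av{|v|^3}\lesssim L^{-1/2}S^{1/2}$, we get
\begin{equation}\label{R5}
|R_5|\lesssim|\eta|\big(L^{-1/2}\delta+L^{-3/2}S^{1/2}+|a|^3+|b|^3\big).
\end{equation}
The low frequencies of $u$ are controlled through
\begin{equation}\label{low}
(\gamma-1)u=\tfrac12u^2-r-Dq .
\end{equation}
Testing with $\omega$ and with $L(x-\zeta)^{-2}$ gives
\begin{equation}\label{a}
|a|+a_1\lesssim\delta+S+L^{-2}\qquad(c\neq0,1).
\end{equation}

\noindent\emph{Case 1: $c\in I$.} Here $q-cu=r$, $\av{r^2}\lesssim\delta^2$ and $S\lesssim L^{-1}$. By (\ref{low}), (\ref{a}) and Lemma \ref{weights}(c),
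\[
|a|+a_1+L^{1/2}\big(\cN(u)+\cN(q)\big)\lesssim\delta+L^{-1}.
\]
As also $|a|\lesssim L^{-1/2}$, we have $a^4+|a|^3\lesssim L^{-1/2}\delta^2+L^{-3}$. Testing (\ref{low}) with $\tilde\omega$ and using H\"older's inequality,
\[
|b|\lesssim\frac1L+\frac1L\Big(\int r^2X^{-2}\Big)^{1/6}\|r\|^{2/3}\Big(\int X^{-4/3}\Big)^{1/2}.
\]
Thus $|b|^3\lesssim L^{-3}+L^{-1}\delta$. Altogether,
\[
a^4+\sum_j|R_j|\lesssim L^{-1/2}\delta^2+L^{-3/2}\delta+L^{-3}+|\eta|L^{-1/2}\delta+|\eta|L^{-2},
\]
which is admissible.

\medskip
\noindent\emph{Case 2: $0<c\le1$.} Here $\alpha=\gamma$ and $q-\lambda u=r=z+\frac18|f|^2$. We claim that
\begin{equation}\label{coer}
S\lesssim\delta+L^{-2}.
\end{equation}
For $c<1$ this follows from $S=8\av{X^{1/4}(r-z)}$ and $\av{X^{1/2}}\lesssim1$. For $c=1$, (\ref{low}) gives
\begin{equation}\label{c1}
8(z+Dq)=|f|^2+2\re f^2 .
\end{equation}
We use a holomorphic weight, in the manner of Helson and Szeg\H{o}. The function $h=((x-\bar\zeta)/(iL))^{1/4}$ is holomorphic in the upper half-plane. On $\R$ it satisfies $|h|=X^{1/4}$ and $|\arg h|\le\frac\pi8$. The Poisson formula gives $\av{hf^2}=2^{1/4}a^2\ge0$, hence $\av{X^{1/4}\re f^2}\ge-\frac\pi8S$. Since $|D(\omega X^{1/4})|\lesssim\omega/L$, it follows that
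\[
\big(1-\tfrac\pi4\big)S\le8\av{X^{1/4}(z+Dq)}\lesssim\delta+L^{-1}S^{1/2}.
\]
This proves (\ref{coer}).

By (\ref{coer}), $L^{-2}\mu^2=S^2\lesssim\delta^2+L^{-4}$. Young's inequality then shows that the terms
\begin{equation}\label{adm}
L^{-2}S,\quad L^{-1}S^{1/2}\delta,\quad L^{-5/2}\mu^{4/3},\quad|\eta|L^{-3/2}S^{1/2},\quad|\eta|L^{-3/2}\mu^{5/6}
\end{equation}
are admissible. The third leaves the remainder $L^{-7/2}$, and the last leaves $|\eta|^{12/7}L^{-8/7}$.

If $c<1$, then $|a|\lesssim\min(L^{-1/2},\delta+L^{-2})$ by (\ref{a}), so $a^3$ and $a^4$ are admissible. If $c=1$, the coefficient of $a^3$ in $R_1$ is zero. Averaging (\ref{c1}) gives $3a^2\le8\av{z+Dq}$, and hence $\frac1{64}a^4\le\frac29\delta^2+CL^{-2}S$.

In both cases $\av{|r|}\lesssim\delta+S$. Therefore $R_1$ is admissible, and (\ref{R3}), (\ref{R4}) give
\[
|R_3|+|R_4|\lesssim L^{-1}S^{1/2}\delta+L^{-5/2}\mu^{3/2}.
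\]
Next, $|R_2|\le\cN(r)\cN(q)$ and $\cN(q)\lesssim L^{-1}\mu^{1/2}$. If $c<1$, this gives $|R_2|\lesssim L^{-1}S^{1/2}\delta$. If $c=1$, then $r=\frac12u^2-Dq$, and $\int u^2X^{-3/2}\lesssim\mu^{6/7}$ by H\"older's inequality. Lemma \ref{weights}(c) then yields
\[
|R_2|\lesssim L^{-5/2}\mu^{19/14}+L^{-2}S .
\]
Finally,
\[
|a|+|b|\lesssim\frac1L\int|u|X^{-1}\lesssim L^{-1/2}\Big(\int u^2X^{-35/36}\Big)^{1/2}\lesssim L^{-1/2}\mu^{5/18}.
\]
Since $\mu\lesssim1$ and $\frac{19}{14}>\frac43$, we conclude from (\ref{R5}) and (\ref{adm}) that $R_2,\dots,R_5$ are admissible.

\medskip
\noindent\emph{Case 3: $c=0$.} Now $\beta=\lambda=0$ and $\delta^2=\frac12\av{q^2}$. Only $R_2$ and $R_5$ remain, and $|R_2|\lesssim L^{-1}\delta^2$. Let $\chi=L/(x-\zeta)$ and $g=u+\frac12u^2=Mq$. We have $\|\chi g\|_{H^{1/3}}\lesssim1$, and $\|\chi g\|_{H^{-1}}\lesssim\|\chi q\|$ by Lemma \ref{weights}(a). Lemma \ref{nojump} and interpolation give $\|\chi u\|\lesssim\|\chi g\|\lesssim\|\chi q\|^{1/4}$. Hence
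\[
|R_5|\lesssim|\eta|L^{-1}\|\chi u\|\lesssim|\eta|L^{-1}(L\delta^2)^{1/8},
\]
which is admissible.
\endproof

\section{Rigidity of solitary wave solutions}
The aim of this section is to classify the solutions for which the right-hand side of (\ref{formal}) is integrable in time. Throughout the section $b=0$.

\begin{theo}\label{rigid}
Let $c\in I$ and let $U$ be a solution with $\int_0^\infty\cD_c(U(t))\,dt<\infty$. Then $U(0)$ is zero or a translate of $Q_c$.
\end{theo}
\proof
Let $f,r,z$ be associated with $U$. Recall that $r=q-cU$ and that $\cD_c$ is comparable to $\|z\|^2+\|r\|_{H^{1/2}}^2$.

\medskip
\noindent\emph{Step 1: $U$ approaches a sum of $N$ equal waves.} The map $t\mapsto r(t)$ is Lipschitz with values in $L^2$, so $\|r(t)\|\to0$. Apply Theorem \ref{prof} to $U(t_n)$, where $t_n\to\infty$. Each profile satisfies $r=0$, so it is a translate of $Q_c$ by Theorem \ref{known}(a). In particular their number $N$ is finite.

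Write $U=\sum_{j\le N}Q_j+w$ with $Q_j=Q_c(\cdot-x_j)$. Then
\begin{equation}\label{weq}
\Big(cD+c-1-\sum_jQ_j\Big)w=\frac12w^2+\sum_{j<k}Q_jQ_k-Mr .
\end{equation}
Along our sequence $w\to0$ in $L^4$. Since $M^{-1}(cD+c-1)$ is invertible on every $H^s$, we get $w\to0$ in $L^2$. Hence $P(U)=NP(Q_c)$, so $N$ does not depend on the sequence. If moreover $\cD_c(U(t_n))\to0$, then $w\to0$ in $H^{1/2}$, and so $F(U)=NF(Q_c)$. For $N\le1$ the theorem now follows from Lemma \ref{var}. Suppose that $N\ge2$.

\medskip
\noindent\emph{Step 2: the waves separate slowly.} For large $t$ choose $x_1(t)\le\dots\le x_N(t)$ minimizing $\|w(t)\|$. The minimum is attained, because the infimum is small, whereas $\liminf\|w\|\ge\|Q_c\|$ if a center escapes to infinity. By Step 1 and Remark \ref{centers},
\[
\|w(t)\|\to0,\qquad(w,Q_j')=0,\qquad d(t):=\min_j(x_{j+1}-x_j)\to\infty .
\]
Since $U_t+cU_x=-r_x$,
\[
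\|U(t,\cdot+ct)-U(s,\cdot+cs)\|_{H^{-1}}\le\int_s^t\|r\|\,d\tau .
\]
By Remark \ref{centers} there is $\epsilon_0>0$ such that, for large $s<t$, the condition $\int_s^t\|r\|\le\epsilon_0$ implies $|x_j(t)-x_j(s)-c(t-s)|\le1$ for all $j$. Cutting the time axis into such intervals we get
\[
d(t)\le C\Big(1+\int_0^t\|r\|\,d\tau\Big)\le C't^{1/2}.
\]
As $\cD_c(U(t))$ is integrable, there is a sequence of times tending to infinity along which
\begin{equation}\label{small}
\|z\|+\|r\|_{H^{1/2}}=o(1/d).
\end{equation}

\noindent\emph{Step 3: repulsion.} Along this sequence $\|w\|_{H^{1/2}}\to0$ by Step 1. We claim that $\|w\|_{H^{1/2}}=o(1/d)$. Otherwise pass to a subsequence on which $d\|w\|_{H^{1/2}}$ is bounded below, and let $W=w/\|w\|_{H^{1/2}}$. Since $\|Q_jQ_k\|\lesssim d^{-2}$ for $j\ne k$, (\ref{weq}) and (\ref{small}) give
\[
\Big(cD+c-1-\sum_jQ_j\Big)W\to0\quad\text{in }H^{-1/2}.
\]
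Every weak limit of $W(\cdot+x_j)$ lies in the kernel of $cD+c-1-Q_c$ and is orthogonal to $Q_c'$. It vanishes by Theorem \ref{known}(b). Thus $Q_jW\to0$ in $L^2$ for all $j$, and so $W\to0$ in $H^{1/2}$. This is absurd, and the claim follows.

Let $\ell=c/(c-1)>0$ and
\[
f_j=Q_j+i\Hi Q_j=\frac{4ci}{x-x_j+i\ell},\qquad\text{so that}\quad|f_j|^2=4(c-1)Q_j .
\]
By (\ref{rz}), $8(r-z)=|f|^2-4(c-1)U$. The claim and (\ref{small}) therefore imply
\begin{equation}\label{cross}
\Big\|\sum_{j\ne k}f_j\bar f_k\Big\|=o(1/d).
\end{equation}
On the other hand,
\[
f_j\bar f_k=\frac{16c^2}{x_j-x_k-2i\ell}\Big(\frac1{x-x_j+i\ell}-\frac1{x-x_k-i\ell}\Big).
\]
Summing, we find in $L^2$
\[
\sum_{j\ne k}f_j\bar f_k=8c\sum_j\vartheta_j\Hi Q_j+O(d^{-2}),\qquad\vartheta_j=\sum_{k\ne j}\frac1{x_j-x_k}.
\]
The functions $\Hi Q_j$ are asymptotically orthogonal. As in the Calogero--Moser system, the terms of $\sum\vartheta_j^2$ with three distinct indices cancel, so that $\sum_j\vartheta_j^2=\sum_{j\ne k}(x_j-x_k)^{-2}\ge d^{-2}$. This contradicts (\ref{cross}).
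\endproof

\section{Asymptotic profiles}
Fix a solution $u$ and $c\in\R$, and abbreviate $\cM(t,\zeta)=\cM(u(t),\zeta)$. On the path
\[
\zeta_0(t)=ct+i\,t^{m/(m+\sigma)}
\]
the error in (\ref{ineq}) is $O(t^{-m(1+\sigma)/(m+\sigma)})$, which is integrable at infinity. Since $\cM$ is bounded, the limit
\begin{equation}\label{Minf}
\cM_\infty(c)=\lim_{t\to\infty}\cM(t,\zeta_0(t))
\end{equation}
exists. We now compare nearby points with this path.

\begin{lemm}\label{harnack}
If $t_n\to\infty$, $\zeta_n/t_n\to c$ and $L_n=\im\zeta_n\ge L_0$, then
\[
|\cM(t_n,\zeta_n)-\cM_\infty(c)|\le CL_n^{-\theta}+o(1).
\]
\end{lemm}
\proof
Let $0<\epsilon<\frac16$. Consider two points $(t,\zeta)$ and $(t+\tau,\zeta')$ with heights $L,L'\in[L_0,\epsilon\tau]$ and with $|\zeta'-\zeta-c\tau|\le\epsilon\tau$. In the frame moving with speed $c$, we join them by going up to the height $\epsilon\tau$, moving horizontally, and going down. On the vertical parts, the speed at height $h$ is
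\[
V(h)=\max\big(h^{-\sigma/m},\,6(\epsilon h/\tau)^{1/2}\big)\le1 .
\]
Each vertical part takes a time at most $\tau/3$. The horizontal part is run in the remaining time, with speed at most $3\epsilon$.

The integral of the error in (\ref{ineq}) on the way up is bounded by
\[
C\int_L^{\epsilon\tau}\Big(\frac{V^{m-1}}h+\frac1{h^{1+\sigma}V}\Big)dh\lesssim L^{-\theta}+\epsilon^{m-1},
\]
and similarly on the way down. On the horizontal part it is $O(\epsilon^{m-1}+\tau(\epsilon\tau)^{-1-\sigma})$. Hence
\[
\cM(t+\tau,\zeta')\ge\cM(t,\zeta)-C\big(L^{-\theta}+L'^{-\theta}+\epsilon^{m-1}+\epsilon^{-1-\sigma}\tau^{-\sigma}\big).
\]
For large $n$, apply this from $(t_n/2,\zeta_0(t_n/2))$ to $(t_n,\zeta_n)$, and from $(t_n,\zeta_n)$ to $(2t_n,\zeta_0(2t_n))$. Then let $n\to\infty$ and $\epsilon\to0$.
\endproof

\begin{lemm}\label{speed}
There is $c_*>1$ such that $\int_{|x|>c_*t}|M^{1/2}u(t)|^2dx\to0$ as $t\to\infty$.
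\end{lemm}
\proof
Take $\zeta=y+kt+iL$ with constants $y,k,L$. By Lemma \ref{local},
\[
\frac{dF_\varphi}{dt}=\av{\tfrac12uq+\tfrac1{12}u^3}-\tfrac12(u,K_\varphi q)-\tfrac k2(\omega u,Mu).
\]
The first two terms are $O(\|M^{1/2}(\psi u)\|^2)$, by Lemma \ref{weights}(c),(d) and the bound $\av{|u|^3}\le\|u\|\,\|\psi u\|_{L^4}^2$. By Lemma \ref{weights}(b), $(\omega u,Mu)\ge\frac12\|M^{1/2}(\psi u)\|^2$. So $F_\varphi$ is nonincreasing if $k$ is large, independently of $y$ and $L$. With $c_*=k+1$, (\ref{Fpos}) gives
\[
\limsup_{t\to\infty}\int_{x>c_*t}|M^{1/2}u(t)|^2\le\int\varphi|_{t=0}\,|M^{1/2}u(0)|^2+O(L^{-1}).
\]
Let $y\to\infty$ and then $L\to\infty$. The region $x<-c_*t$ is treated in the same way, with $1-\varphi$ and $-k$.
\endproof

\begin{theo}\label{limits}
Suppose that $t_n\to\infty$ and $u(t_n,\cdot+x_n)\rightharpoonup U_0\ne0$ in $H^{1/2}$. Then, along a subsequence, $x_n/t_n\to c\in I\cap[-c_*,c_*]$, and $U_0$ is a translate of $Q_c$.
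\end{theo}
\proof
By Lemma \ref{speed} we may assume that $x_n/t_n\to c\in[-c_*,c_*]$. Let $U$ be the solution with datum $U_0$. By Proposition \ref{wp}, $u(t_n+s,\cdot+x_n)\rightharpoonup U(s)$ for every $s$.

Fix $T>0$ and $L\ge L_0$. Integrate (\ref{ineq}) along $\zeta=x_n+cs+iL$, $t=t_n+s$, $0\le s\le T$, and apply Lemma \ref{harnack} at both ends. For fixed $\zeta$, the functional $\delta(\cdot,\zeta)$ is weakly lower semicontinuous, because the embedding of $H^{1/2}$ in $L^4$ is locally compact. Fatou's lemma gives
\[
\int_0^T\delta(U(s),cs+iL)^2ds\le C\big(L^{-\theta}+TL^{-1-\sigma}\big).
\]
As $L\to\infty$, we have $b\to0$ and $\sqrt{\pi L}\,\psi\to i$ pointwise and boundedly. Hence $\cD_c(U(s))\le\liminf\pi L\,\delta(U(s),cs+iL)^2$, and
\[
\int_0^T\cD_c(U(s))\,ds\le C\lim_{L\to\infty}L^{1-\theta},
\]
with $C$ independent of $T$.

If $c\in[0,1]$, then $\theta>1$ and $\cD_c(U(s))=0$ for almost every $s$. For $0<c\le1$ this means $r=z=0$, so $U(s)=0$ by (\ref{rz}). For $c=0$ it means $q=0$, so $U(s)=0$ by Lemma \ref{nojump}. Both contradict $F(U_0)>0$. Therefore $c\in I$ and $\theta=1$, and Theorem \ref{rigid} applies.
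\endproof

\section{Soliton resolution}
We can now prove the main result. The symmetry $u(t,x)\mapsto u(-t,-x)$ gives the corresponding statement for $t\to-\infty$.

\begin{theo}\label{main}
Let $u$ be the solution of (\ref{rbo}) with datum $u_0\in H^{1/2}(\R)$. There are $N\in\{0,1,\dots,\infty\}$, a family of $N$ speeds $c_j\in(-\infty,0)\cup(1,\infty)$ with $\sum_jF(Q_{c_j})\le F(u_0)$, and functions $x_j(t)$ with
\[
x_j(t)/t\to c_j,\qquad|x_j(t)-x_k(t)|\to\infty\quad(j\ne k)\qquad\text{as }t\to\infty,
\]
such that $w_J(t)=u(t)-\sum_{j\le J}Q_{c_j}(\cdot-x_j(t))$ has the following properties.

(a) For $2<p<\infty$,
\[
\lim_{J\to N}\ \limsup_{t\to\infty}\|w_J(t)\|_{L^p(\R)}=0 .
\]

(b) For each $\epsilon>0$, only finitely many speeds lie outside $(-\epsilon,1+\epsilon)$. If all of them have index at most $J$, then
\[
\lim_{t\to\infty}\int_{x/t\notin(-\epsilon,1+\epsilon)}|M^{1/2}w_J(t)|^2dx=0 .
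\]
\end{theo}
\proof
\emph{Step 1: resolution along subsequences.} By Theorems \ref{prof} and \ref{limits}, every sequence of times tending to infinity has a subsequence along which
\begin{equation}\label{dec}
u(t_n)=\sum_{j\le J}Q_{c_j}(\cdot-x_n^j)+w_n^J,\qquad x_n^j/t_n\to c_j,
\end{equation}
with the properties stated in Theorem \ref{prof}. Write $F_j=F(Q_{c_j})$. Since $\sum F_j\le F(u_0)$, (\ref{values}) shows that the speeds can accumulate only at $1$. For the moment they may depend on the subsequence.

\medskip
\noindent\emph{Step 2: there is no radiation outside the cone.} Fix a small $\epsilon>0$. Choose $\Phi\in C_c^\infty(I)$ which, extended by zero, is nondecreasing on $[-c_*,c_*]$ and does not vanish at $-\epsilon$ or at $1+\epsilon$. Regarding $\lambda$ as a function on $I$, put
\[
G(t)=F_{(\lambda\Phi)(\cdot/t)}-P_{\Phi(\cdot/t)} .
\]
Consider a subsequence as in Step 1. Take $J$ such that $c_j\notin\operatorname{supp}\Phi$ for $j>J$, and let $w_n=w_n^J$ and $W_n=M^{1/2}w_n$.

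For $g\in C_c^\infty(\R)$ write $g_n=g(\cdot/t_n)$. The operator $M^{-1}$ has spectrum $[0,1]$, and $\|[M^{-1},g_n]\|\to0$ by (\ref{comm}). As in the construction of semiclassical measures, we may therefore extract a further subsequence and find a finite measure $\nu\ge0$ on $\R\times[0,1]$ such that
\[
\tfrac12(g_nW_n,M^{-k}W_n)\to\int g(c)s^k\,d\nu(c,s),\qquad k=0,1,2,\dots
\]
By Lemma \ref{speed}, $\nu$ is supported in $|c|\le c_*$.

If $\operatorname{supp}g\subset\operatorname{supp}\Phi$, then $g_nw_n\to0$ in $L^p$ for $2<p<\infty$. Consequently
\[
g_n\Big(q(t_n)-\sum_{j\le J}c_jQ_{c_j}(\cdot-x_n^j)-M^{-1}w_n\Big)\to0\quad\text{in }L^2 .
\]
Cross terms vanish in the limit because $w_n(\cdot+x_n^j)\rightharpoonup0$ for $j\le J$. Thus, with $\lambda_j=\lambda(c_j)$,
\begin{align*}
F_{g_n}&\to\sum g(c_j)F_j+\int g\,d\nu,&\int g_n\Big(\frac{uq}2+\frac{u^3}{12}\Big)&\to\sum g(c_j)c_jF_j+\int gs^2d\nu,\\
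P_{g_n}&\to\sum g(c_j)\lambda_jF_j+\int gs\,d\nu,&\frac12\int g_nq^2&\to\sum g(c_j)c_j\lambda_jF_j+\int gs^3d\nu .
\end{align*}
We compute $G'$ by Lemma \ref{local}, taking into account the time dependence of the weights. The terms with $K_\varphi$ are $O(t^{-2})$. The solitary waves cancel in both $G$ and $tG'$, and we obtain
\[
G(t_n)\to\int\Phi\,(\lambda-s)\,d\nu,\qquad t_nG'(t_n)\to-\int\big[\lambda'\Phi+(\lambda-s)\Phi'\big](c-s^2)\,d\nu .
\]
For $c\in I$ with $|c|\le c_*$, the numbers $\lambda-s$ and $c-s^2$ have the sign of $c$, while $c\Phi\ge0$, $\Phi'\ge0$ and $\lambda'>0$. So there is $k_0>0$, depending only on $\Phi$, with
\[
\big[\lambda'\Phi+(\lambda-s)\Phi'\big](c-s^2)\ge k_0\,\Phi\,(\lambda-s)\ge0
\]
on the support of $\nu$. The original sequence of times was arbitrary, so $tG'+k_0G\le o(1)$ as $t\to\infty$. Integrating gives $\limsup G\le0$. Hence $\nu$ vanishes where $\Phi\ne0$, for every subsequence. Together with Lemma \ref{speed}, this proves
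\begin{equation}\label{ext}
\int_{x/t_n\notin(-\epsilon,1+\epsilon)}|M^{1/2}w_n^J|^2dx\to0 .
\end{equation}
Waves with speed in $(-\epsilon,1+\epsilon)$ do not affect this limit, so (\ref{ext}) holds for every $J$ as in (b).

\medskip
\noindent\emph{Step 3: the speeds do not depend on the subsequence.} Let $c\in I$ be different from all the $c_j$. We evaluate (\ref{Minf}) along $t_n$. The width of the weight tends to infinity and is $o(t_n)$, so (\ref{Fpos}), (\ref{dec}) and (\ref{ext}) give
\begin{align*}
\cM_\infty(c)&=\sum_jF_j\,(\lambda_j-\lambda(c))_+&&\text{if }c>1,\\
\cM_\infty(c)&=P(u_0)-\lambda(c)F(u_0)+\sum_jF_j\,(\lambda(c)-\lambda_j)_+&&\text{if }c<0 .
\end{align*}
The left-hand sides depend only on $u$. The right-hand sides are piecewise linear functions of $\lambda(c)$. Their corners determine the speeds, and the jumps of their slopes determine the multiplicities.

\medskip
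\noindent\emph{Step 4: choice of the centers.} Fix any enumeration of the speeds. Let $c$ be one of them, with multiplicity $k$. Choose a compact interval $Y\subset I$ which contains $c$ in its interior and contains no other speed. Define the corresponding $k$ centers, in increasing order, as points of $tY$ which minimize
\[
\Big\|u(t)-\sum_{j:\,c_j=c}Q_c(\cdot-x_j)\Big\|_{L^2(tY)} .
\]
Along any subsequence as in Step 1, this minimum tends to zero by (\ref{ext}). By Remark \ref{centers}, after relabelling the profiles, $x_j(t_n)-x_n^j\to0$ for every $j$.

The assertions on the centers and part (b) thus hold along a subsequence of every sequence of times, and hence as $t\to\infty$. In the same way,
\[
\lim_{t\to\infty}\|w_J(t)\|_{L^p}^p=\sum_{j>J}\|Q_{c_j}\|_{L^p}^p\le C_p\sum_{j>J}F_j^{p/2},
\]
which proves (a).
\endproof

\subsection{Asymptotic stability and nonexistence of breathers}
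The first application covers the whole family (\ref{Q}), including the waves of depression which travel to the left.

\begin{coro}
Let $c\in I$ and $\epsilon>0$. If $u_0$ is sufficiently close to $Q_c$ in $H^{1/2}$, then there are $c_+\in I$ with $|c_+-c|<\epsilon$, and $x(t)$ with $x(t)/t\to c_+$, such that
\[
\lim_{t\to\infty}\int_{x/t\notin(-\epsilon,1+\epsilon)}\big|M^{1/2}\big(u(t)-Q_{c_+}(\cdot-x(t))\big)\big|^2dx=0 .
\]
\end{coro}
\proof
By Theorem \ref{main},
\[
F(u_0)=\sum_jF_j+F_*,\qquad P(u_0)=\sum_j\lambda_jF_j+P_*,\qquad0\le P_*\le F_*,
\]
where $F_*$ and $P_*$ are the limits of $F(w_J)$ and $\frac12\|w_J\|^2$. So $P(u_0)/F(u_0)$ is an average of the $\lambda_j$ and of a number in $[0,1]$. As $u_0\to Q_c$, this ratio tends to $\lambda(c)\notin[0,1]$. Hence some speed, say $c_1$, has the sign of $c$ and satisfies $|c_1|\ge|c|-o(1)$. Since $\sum F_j\le F(u_0)$, (\ref{values}) gives $c_1=c+o(1)$ and $\sum_{j\ge2}F_j=o(1)$. All other speeds then lie in $(1,1+\epsilon)$, and Theorem \ref{main}(b) applies with $J=1$.
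\endproof

\begin{coro}
Suppose that $\{u(t,\cdot+y(t)):t\ge0\}$ is relatively compact in $H^{1/2}$ for some function $y$. Then $u$ is zero or a solitary wave. In particular, (\ref{rbo}) has no other finite energy solutions which are periodic in time up to translations.
\end{coro}
\proof
Along a sequence $t_n\to\infty$, the functions $u(t_n,\cdot+y(t_n))$ converge strongly. By Theorem \ref{limits}, the limit is zero or a translate of some $Q_c$. The conclusion follows from the conservation of $F$ and $P$ and Lemma \ref{var}.
\endproof

\end{document}
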